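\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\oE}{\overline{\mathcal E}}
\newcommand{\oF}{\overline{\mathcal F}}
\newcommand{\oK}{\overline K}
\newcommand{\tk}{\tilde k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bx}{\mathbf x}
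\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\title[Zeta Values in Higher Dimension]{A Pole Map and the Relations among Zeta Values of Higher-Dimensional Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all algebraic relations among the values at positive integers of Kapranov's characteristic $p$ zeta function of a variety of dimension at least two. We show that the associated multiple zeta values are linearly independent over the algebraic closure of the function field, and we prove a Lindemann--Weierstrass theorem for the exponential of the coordinate ring. None of these zeta values is algebraic over the logarithms of $t$-modules. Over a prime field we also determine all algebraic points, with arbitrary $p$-adic exponent, at which the zeta function takes an algebraic value. In that case we prove algebraic independence at non-integer exponents, and the analogue of Goss's Riemann hypothesis for every exponent.
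\end{abstract}

\subjclass[2020]{Primary 11M38; Secondary 11G09, 11J93, 11M32}
\keywords{Goss zeta function, higher local fields, multiple zeta values, algebraic independence, Anderson $t$-modules}

\maketitle
\tableofcontents

\section{Introduction}

The values of the Riemann zeta function can be read off from $1/(e^x-1)$, through its Taylor coefficients or through its Mellin transform. Both descriptions have counterparts for the sums $\sum a^{-s}$ over monic $a\in\F_q[\theta]$. The first is due to Carlitz. The second is due to Green \cite{Gre22}, and has been extended by Gezmi\c{s} and Green \cite{GG26}. It rests on the theorem of Anderson and Thakur \cite{AT90} that these sums are, up to rational factors, coordinates of logarithms of $t$-modules.

This link with $t$-modules and $t$-motives is what makes it possible to find all relations among zeta values. Chang and Yu \cite{CY07} found them for $\F_q[\theta]$, and Green and Ngo Dac \cite{GND20} for elliptic curves. The linear relations among Thakur's multiple zeta values for $\F_q[\theta]$ were determined in \cite{CCM23,IKLNP24}.

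In 1995 Kapranov \cite{Kap95} extended the Carlitz--Goss zeta function from curves to varieties of any dimension, and Tanuma \cite{Tan95} studied the corresponding exponential function. We know of no earlier independence theorem for their values. In this paper we find all relations among the zeta and multiple zeta values in every dimension $n\ge2$.

We first state our theorems for $A=\F_q[\theta_1,\dots,\theta_n]$, where $q$ is a power of $p$. Let $K$ be the fraction field of $A$. Order the monomials as in Example \ref{Ex:poly}, so that total degree is compared first. Let $m(a)\in\Z^n$ record the leading monomial of $a$, and let $A_+$ be the set of monic polynomials. In the completion of $K$ for the total degree, put
\[
\zeta_A(s_1,\dots,s_r)=\sum_{\substack{a_i\in A_+\\ m(a_1)>\dots>m(a_r)}}\frac1{a_1^{s_1}\cdots a_r^{s_r}},
\qquad e_A(W)=W\prod_{0\ne a\in A}\Bigl(1-\frac Wa\Bigr).
\]

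\begin{theorem}[Special case of Theorems \ref{T:MZV}, \ref{T:zeta} and \ref{T:LW}]\label{T:A}
Let $n\ge2$.
\begin{enumerate}
\item The element $1$ and the values $\zeta_A(s_1,\dots,s_r)$, for all $r\geq1$ and all $s_i\ge1$, are linearly independent over $\oK$.
\item The values $\zeta_A(q^j-1)$ for $j\ge1$, together with the values $\zeta_A(s)$ for $s\geq 1$ with $p\nmid s$ and $(q-1)\nmid s$, are algebraically independent over $\oK$. Every $\zeta_A(s)$ with $s\geq1$ is a polynomial in these over $\F_p$.
\item If $\xi_1,\dots,\xi_r\in\oK$ are $\F_q$-linearly independent modulo $A$, then $e_A(\xi_1),\dots,e_A(\xi_r)$ are algebraically independent over $\oK$.
\end{enumerate}
\end{theorem}

All three statements are false for $n=1$. There even Thakur's conjecture that multiple zeta values are independent over $\F_q$ fails \cite{IKN26}, and the Lindemann--Weierstrass theorem \cite{Thi95} requires independence over $K$.

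We prove Theorem \ref{T:A} over a field which contains the logarithms of algebraic points on all $t$-modules over $\oK$. So for $n\ge2$ no zeta value is given by a logarithm formula as in \cite{AT90,Gre22} (Corollary \ref{C:nolog}), and a different method is needed.

Our method also reaches non-integer arguments. Kapranov's function $\zeta_A(\bx,y)$ depends on $\bx=(x_1,\dots,x_n)$ and on an exponent $y\in\Z_p$; see \eqref{E:Kap}.

\begin{theorem}[Special case of Theorems \ref{T:RH} and \ref{T:nonint} and Corollary \ref{C:all}]\label{T:B}
Let $n\ge2$ and $q=p$.
\begin{enumerate}
\item For $\bx\in(\oK^\times)^n$ and $y\in\Z_p$, the value $\zeta_A(\bx,y)$ is algebraic if and only if $y\in\{0,-1,-2,\dots\}$.
\item Values at such points are algebraically independent over $\oK$ if their exponents lie in distinct nonzero orbits of multiplication by $p$ on $\Z_p/\Z$.
\item For fixed $x_2,\dots,x_n\in\oK^\times$ and any $y\in\Z_p$, all but finitely many zeros in the variable $x_1$ are simple and lie in $K_\infty(x_2,\dots,x_n)$. Here $K_\infty$ is the local field at infinity.
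\end{enumerate}
\end{theorem}

For $n=1$, to our knowledge, even the transcendence of the value at $(1,1/2)$ is open. Part (3) is the analogue of Goss's Riemann hypothesis, proved for $\F_q[\theta]$ in \cite{Wan96,DV96,She98} and for ordinary curves in \cite{KMU23}. It comes from the digit argument of Diaz-Vargas, whereas the other parts use the new method. We do not treat non-integer exponents when $q\ne p$.

The idea goes back to Eisenstein's theorem that the coefficients of an algebraic power series have only finitely many primes in their denominators. When $n\ge2$, a zeta value is a series whose coefficients are functions on the divisor at infinity. Each prime of that divisor given by an irreducible form of degree $d$ first appears as a pole in the terms of degree $d$. We show that these poles define a ring homomorphism $\Delta$, which we call the pole map. It fixes $\oK$ and satisfies
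\[
\Delta\zeta_A(s_1,\dots,s_r)=\zeta_A(s_1,\dots,s_r)+G_{s_1}(T)\,\zeta_A(s_2,\dots,s_r),
\]
where $G_s$ is a Goss polynomial. It takes the place of a motivic Galois action.

Section \ref{S:Review} gives the definitions for a general variety. We construct $\Delta$ in Section \ref{S:Pole} and apply it to integer arguments in Section \ref{S:Relations}. Section \ref{S:padic} treats $p$-adic exponents.

\section{Review of Kapranov's Zeta Function}\label{S:Review}

Let $X$ be a smooth, projective, geometrically connected variety of dimension $n\ge2$ over $\F_q$. Let $D\subset X$ be a smooth ample divisor; it is geometrically connected since $n\geq2$. Fix a point $\infty\in D(\F_q)$ and local parameters $z_1,\dots,z_n$ at $\infty$ such that $z=z_1$ is a local equation of $D$. Put
\[
A=H^0(X\setminus D,\cO_X),\qquad K=\F_q(X),\qquad k=\F_q(D).
\]
Expansion at $\infty$ gives embeddings
\[
k\subset k_\infty=\F_q((z_n))\cdots((z_2)),\qquad K\subset K_\infty=k_\infty((z)).
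\]
Let $v$ be the $z$-adic valuation, and let $\C_\infty$ be the completion of $\oK_\infty$. All limits are taken with respect to $v$. For $f\in K_\infty^\times$, let $\lc(f)\in k_\infty^\times$ be the coefficient of $z^{v(f)}$.

Each $f\in K_\infty^\times$ has a lexicographically lowest term $c\,\bz^{\nu(f)}$, with $c\in\F_q^\times$ and $\nu(f)\in\Z^n$. The map $\nu$ is a valuation whose first coordinate is $v$. We write $f=c\,\bz^{\nu(f)}\langle f\rangle$ and call $f$ monic if $c=1$. The binomial series defines $\langle f\rangle^y$ for $y\in\Z_p$.

For $0\ne a\in A$ set $m(a)=-\nu(a)$ and $\deg a=-v(a)$. Let $\Gamma$ be the ordered set of all $m(a)$, and write $\deg m$ for the first coordinate of $m$. The monic $a\in A$ with $m(a)=m$ form a coset of the finite vector space
\[
V_m=\{0\}\cup\{b\in A\setminus\{0\}: m(b)<m\}.
\]
Let $A_{<d}=H^0(X,\cO((d-1)D))$ and $N_d=\dim A_{<d}$. There are constants $c,C>0$ such that
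\begin{equation}\label{E:growth}
N_{d+1}-N_d\ge cd\quad(d\gg0),\qquad \lVert m\rVert\le C\deg m\quad(m\in\Gamma).
\end{equation}
The first bound holds because the Hilbert polynomial has degree $n\ge2$. The second is the boundedness of the Okounkov body \cite[Lemma 1.10]{LM09}.

\begin{example}\label{Ex:poly}
For $A=\F_q[\theta_1,\dots,\theta_n]$, take $X=\mathbb P^n$, $z=1/\theta_1$ and $z_i=\theta_i/\theta_1$ for $i\ge2$. Then $m(\theta_1^{e_1}\cdots\theta_n^{e_n})=(\sum e_i,-e_2,\dots,-e_n)$.
\end{example}

\begin{definition}
Let $S_m(s)=\sum a^{-s}$ and $\Sigma_m(y)=\sum\langle a\rangle^{-y}$, where both sums run over the monic $a\in A$ with $m(a)=m$. For a tuple $\fs=(s_1,\dots,s_r)$ of positive integers, and for $(\bx,y)\in(\C_\infty^\times)^n\times\Z_p$, set
\begin{equation}\label{E:Kap}
\zeta_A(\fs)=\sum_{m_1>\dots>m_r}S_{m_1}(s_1)\cdots S_{m_r}(s_r),\qquad
\zeta_A(\bx,y)=\sum_{m\in\Gamma}\bx^{-m}\Sigma_m(y).
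\end{equation}
We put $\zeta_A(\emptyset)=1$. The second series equals $\zeta_A(s)$ when $y=s$ and $x_i=z_i^{-s}$.
\end{definition}

The convergence that we need follows from \eqref{E:Sbound} and Lemma \ref{L:digits} below.

For an $\F_q$-subspace $V\subset A$, the function $e_V(W)=W\prod_{0\ne b\in V}(1-W/b)$ is entire and $\F_q$-linear, with kernel $V$. Its coefficients satisfy $v\ge0$. We write $e_A(W)=\sum_j\alpha_jW^{q^j}$, so that $\alpha_0=1$. The Goss polynomials (see \cite{Gos96,Tha04}) are defined by
\[
\frac{T}{1-Te_V(W)}=\sum_{s\ge1}G_{s,V}(T)W^{s-1},\qquad G_s=G_{s,A}.
\]
Thus $G_{s,V}$ is monic of degree $s$ and divisible by $T$. Its coefficients are universal polynomials over $\F_p$ in the coefficients of $e_V$ modulo $W^s$. Also $G_{s,V}(\epsilon T)=\epsilon^sG_{s,V}(T)$ for $\epsilon\in\F_q^\times$. For finite $V$ and $a\notin V$, the logarithmic derivative of $e_V(a-W)$ gives
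\begin{equation}\label{E:Goss}
\sum_{b\in V}(a+b)^{-s}=G_{s,V}\bigl(1/e_V(a)\bigr),\qquad\text{where}\quad
\frac1{e_V(a)}=\frac{\prod_{0\ne b\in V}b}{\prod_{b\in V}(a+b)}.
\end{equation}

Suppose that $\deg a=d\ge1$ and that $V$ is $A_{<d}$ or $V_{m(a)}$. Then $1/e_V(a)$ has valuation
\[
w_d=d+\sum_{0\ne b\in A_{<d}}(d-\deg b).
\]
Since $q^{N_d}\le w_d\le dq^{N_d}$, we obtain from \eqref{E:growth} and \eqref{E:Goss} that
\begin{equation}\label{E:Sbound}
w_{d+1}/w_d\to\infty,\qquad v(S_m(s))\ge w_{\deg m}\quad(s\ge1,\ \deg m\geq1).
\end{equation}

\section{The Pole Map}\label{S:Pole}

\subsection{Two Fields of Coefficients}

Let $\tk$ be the algebraic closure of $k$ in $k_\infty$. The elements $z_2,\dots,z_n$ form a $p$-basis of $k_\infty$. They also form a $p$-basis of every finite extension $k'\subset\tk$ of $k$, because $[k':k'^p]=p^{n-1}$. Hence $k_\infty/k'$ and $k'/k$ are separable.

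\begin{definition}
Let $\cE$ be the union of the rings $R((z))$, where $R$ runs over the finitely generated subrings of $\tk$. Let $\cF$ be the union of the fields $k'((z))$, where $k'\subset\tk$ is finite over $k$. Then $\cE\subset\cF$ are fields. We write $\oE\subset\oF$ for their algebraic closures in $\C_\infty$.
\end{definition}

The following is a form of Eisenstein's theorem.

\begin{lemma}\label{L:regular}
The field $K_\infty$ is a regular extension of $\cE$ and of $\cF$. In particular $K\subset\cE$.
\end{lemma}

\begin{proof}
We treat $\cE$. The proof for $\cF$ is the same, with fields in place of rings.

Write each generator of a ring $R$ as $\sum_\gamma \bz^\gamma r_\gamma^p$ in the $p$-basis $z_2,\dots,z_n$. Let $R'$ be generated by all the $r_\gamma$ and by $z_2,\dots,z_n$. Then $R\subset\sum_\gamma\bz^\gamma R'^p$, since the right side is a ring. So $z_1,\dots,z_n$ is a $p$-basis of both $\cE$ and $K_\infty$, and $K_\infty/\cE$ is separable.

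Now let $f\in K_\infty^\times$ be algebraic over $\cE$, with separable minimal polynomial $Q$. Then $\lc(f)$ is algebraic over $\tk$, so it lies in $\tk$. Subtracting the leading term and repeating shows that all coefficients of $f$ lie in $\tk$. Start Newton's iteration for $Q$ at a long truncation $f_0$ of $f$. The iterates $f_i$ converge to $f$, and all $Q'(f_i)$ have the same leading term. Choose $R$ containing the inverse of its coefficient, and such that $f_0$ and the coefficients of $Q$ lie in $R((z))$. Then every $f_i$ lies in $R((z))$, and so does $f$.

Finally, $K$ is algebraic over $\F_q(z_1,\dots,z_n)\subset\cE$.
\end{proof}

Let $L\subset\oE$ be a finite extension of $\cE$, with basis $\beta=(\beta_1,\dots,\beta_h)$ and $\beta_1=1$. By the lemma, $\beta$ is a basis of $LK_\infty$ over $K_\infty$. Since $K_\infty$ is complete, the valuation of an element differs by a bounded amount from the least valuation of its coordinates. For a subring $R\subset k_\infty$, consider the closed subgroup
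\[
R\{\beta\}=\bigoplus_iR((z))\beta_i .
\]
Once $R$ contains a suitable finite subset of $\tk$, this is a ring containing $A$ and any given finite subset of $L$. The same remarks apply to finite extensions of $\cF$.

\subsection{Primes at Infinity}

An element $b\in A$ of degree $e$ restricts to a nonzero section $\bar b$ of $\cO(eD)|_D$.

\begin{lemma}\label{L:prime}
For infinitely many $d$ there are a monic $a_d\in A$ of degree $d$ and a prime divisor $\fp_d$ of $D$ such that the $\fp_d$ are distinct and, for monic $b\in A$ with $\deg b\le d$,
\[
\ord_{\fp_d}\lc(b)=\begin{cases}1& \text{if } b\in a_d+A_{<d},\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
For infinitely many $d$, some section of $\cO(dD)|_D$ has a prime divisor $\fp_d$ as its divisor. If $n=2$, this holds because every divisor class of large degree on a curve over $\F_q$ contains a closed point, by the Chebotarev theorem. If $n\ge3$, embed $D$ by a multiple of $\cO(D)|_D$. By Poonen's Bertini theorem \cite{Poo04}, it has smooth hypersurface sections over $\F_q$ of every large degree. These are ample and $\dim D\geq2$, so they are connected, hence prime.

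By Serre vanishing the section lifts to $X$ when $d$ is large. After scaling, it equals $\bar a_d$ with $a_d$ monic. The $\fp_d$ have different degrees, so they are distinct.

Let $\sigma$ be the rational section of $\cO(D)|_D$ given by $1/z$, so that $\lc(b)=\bar b/\sigma^{\deg b}$. Discard the finitely many $d$ for which $\fp_d$ occurs in the divisor of $\sigma$. Suppose that $b$ is monic of degree $e\le d$ and that $\bar b$ vanishes along $\fp_d$. Then $\bar b/\bar a_d$ is a nonzero section of $\cO((e-d)D)|_D$. Hence $e=d$ and $\bar b\in\F_q^\times\bar a_d$. As $b$ is monic, $b\in a_d+A_{<d}$. Conversely, every such $b$ has $\bar b=\bar a_d$.
\end{proof}

Whenever $a_d$ or $\fp_d$ is involved, $d$ tends to infinity through the set given by the lemma. Extend $\ord_{\fp_d}$ to a valuation $\ord_d$ of $\tk$, with valuation ring $\cO_d$. Any fixed element of $\tk^\times$ is a unit of $\cO_d$ for large $d$, because the nonzero coefficients of its minimal polynomial over $k$ are. We put
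\[
U_d=1/e_{A_{<d}}(a_d),\qquad\text{so that}\quad v(U_d)=w_d .
\]
The next proposition says that $U_d$ behaves, in the limit, like an indeterminate.

\begin{proposition}\label{P:key}
Let $\beta$ be a basis of a finite extension of $\cE$. Let $H_d\in\cO_d\{\beta\}[T]$ be polynomials of bounded degree which converge coefficientwise to $H$. If $v(H_d(U_d))/w_d\to\infty$, then $H=0$.
\end{proposition}

\begin{proof}
Since $U_d\in K_\infty$, we may treat each coordinate in the basis $\beta$ separately. After multiplying by a fixed power of $z$, we may thus assume that $H_d\in\cO_d[[z]][T]$, with degree at most $r$.

Suppose that $H\ne0$. Choose an integer $c\ge0$ with $H(z^c)\ne0$, and let $\mu=v(H(z^c))$. For large $d$, the series $H_d(z^c)$ and $H(z^c)$ have the same leading term, and its coefficient is a unit of $\cO_d$. So $H_d(z^c)\in z^\mu\cO_d[[z]]^\times$.

Write $V=A_{<d}$ and set
\[
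E=\prod_{b\in V}z^d(a_d+b),\qquad Y=z^{d|V|-c}\prod_{0\ne b\in V}b .
\]
By \eqref{E:Goss} we have $U_d=z^cY/E$. For large $d$ we have $A\subset\cO_d((z))$, so Lemma \ref{L:prime} gives $Y\in z^{w_d-c}\cO_d[[z]]^\times$. It also shows that $E\in\cO_d[[z]]$ has constant term $\lc(a_d)^{|V|}$, which is neither zero nor a unit. Once $w_d>c$, the series $E-Y$ has this same constant term.

The expression $E^rH_d(z^cY/E)$ is a form of degree $r$ in $E$ and $Y$ over $\cO_d[[z]]$. Therefore
\[
E^rH_d(U_d)\equiv Y^rH_d(z^c)\pmod{(E-Y)\cO_d[[z]]}.
\]
The right side is a unit times $z^{r(w_d-c)+\mu}$. By hypothesis the left side has larger valuation when $d$ is large. Hence $E-Y$ divides a power of $z$ in $\cO_d[[z]]$. Comparing lowest terms shows that its constant term is a unit, a contradiction.
\end{proof}

\begin{definition}
Let $\mathcal P$ be the set of $f\in\C_\infty$ with the following property. There are a basis $\beta$ of a finite extension of $\cE$, and a convergent sequence of polynomials $f_d\in\cO_d\{\beta\}[T]$ of bounded degree, such that $v(f-f_d(U_d))/w_d\to\infty$. We put $\Delta f=\lim f_d\in\C_\infty[T]$ and call $\Delta$ the \emph{pole map}.
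\end{definition}

\begin{theorem}\label{T:Delta}
The set $\mathcal P$ is an $\oE$-algebra, and $\Delta$ is a well-defined homomorphism of $\oE$-algebras. For $r,j\geq1$ and $\xi\in\oE$, the elements $\zeta_A(s_1,\dots,s_r)$, $\alpha_j$ and $e_A(\xi)$ lie in $\mathcal P$, and
\begin{align}
\Delta\zeta_A(s_1,\dots,s_r)&=\zeta_A(s_1,\dots,s_r)+G_{s_1}(T)\zeta_A(s_2,\dots,s_r),\label{E:D1}\\
\Delta\alpha_j&=\alpha_j-T^{q-1}\alpha_{j-1}^q,\label{E:D2}\\
\Delta e_A(\xi)&=e_A(\xi)-T^{q-1}e_A(\xi)^q.\label{E:D3}
\end{align}
\end{theorem}

\begin{proof}
If $\beta'$ is a basis of a larger extension, then $\cO_d\{\beta\}\subset\cO_d\{\beta'\}$ for large $d$. So any two sequences may be taken with the same $\beta$, and may be added and multiplied. Proposition \ref{P:key}, applied to the difference of two sequences for the same $f$, shows that $\Delta f$ is well defined. For $f\in\oE$ we can take $f_d=f$.

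Write $V=A_{<d}$ and $m^*=m(a_d)$. By \eqref{E:Goss},
\[
S_{m^*}(s)=S^*(s)+G_{s,V}(U_d),
\]
where $S^*(s)$ is the part of the sum outside $a_d+V$. By Lemma \ref{L:prime}, for large $d$ the ring $\cO_d[[z]]$ contains $S^*(s)$, the coefficients of $G_{s,V}$, and all $S_m(s)$ with $m\neq m^*$ and $\deg m\le d$.

Restrict the sum defining $\zeta_A(\fs)$ to $\deg m_1\le d$, and replace each factor $S_{m^*}(s)$ by $S^*(s)+G_{s,V}(T)$. The result $f_d(T)$ has degree at most $\max s_i$, and $v(\zeta_A(\fs)-f_d(U_d))\ge w_{d+1}$. Now let $d\to\infty$. The terms with $m_1<m^*$ tend to $\zeta_A(\fs)$. Those with $m_1=m^*$ tend to $G_{s_1}(T)\zeta_A(s_2,\dots,s_r)$, since $v(S^*(s_1))\geq w_d$. Those with $m_1>m^*$ tend to $0$ by \eqref{E:Sbound}. This proves \eqref{E:D1}.

Grouping the elements of degree $d$ into the sets $\F_q^\times b+V$ gives
\[
e_{A_{<d+1}}(W)=e_V(W)\prod_b\Bigl(1-\bigl(e_V(W)/e_V(b)\bigr)^{q-1}\Bigr),
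\]
where $b$ runs over the monic elements of degree $d$ modulo $V$. In the factor for $b=a_d$, replace $1/e_V(b)=U_d$ by $T$. By Lemma \ref{L:prime} we get a polynomial $e_d(T,W)$ over $\cO_d[[z]]$, of degree $q-1$ in $T$.

Take either the coefficient of $W^{q^j}$ or the value at $W=\xi$. Since $v(1/e_V(b))=w_d$, the other factors tend to $1$, so $e_d(T,W)$ tends to $e_A(W)-T^{q-1}e_A(W)^q$. The same product formula in higher degrees shows that $e_A(W)-e_d(U_d,W)$ has valuation at least $w_{d+1}-O(1)$. This proves \eqref{E:D2} and \eqref{E:D3}.
\end{proof}

\section{Relations among Zeta and Exponential Values}\label{S:Relations}

In this section $q$ is arbitrary. Recall that $\oK\subset\oE$.

\begin{theorem}\label{T:MZV}
The values $\zeta_A(\fs)$, for all tuples $\fs$ including the empty one, are linearly independent over $\oE$.
\end{theorem}

\begin{proof}
Let $\sum c_\fs\zeta_A(\fs)=0$. We use induction on the greatest length of a tuple in the sum, the case of length $0$ being clear. Applying $\Delta$ gives
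\[
\sum_{s\ge1}G_s(T)\sum_{\fs'}c_{(s,\fs')}\zeta_A(\fs')=0 .
\]
The $G_s$ have distinct degrees, so each inner sum vanishes. By induction all $c_{(s,\fs')}$ are zero, and then so is $c_\emptyset$.
\end{proof}

\begin{remark}
The shuffle formulas of Thakur and Chen \cite{Tha10,Che15} write a product of multiple zeta values as an $\F_p$-linear combination of such values. Chen's proof uses only partial fractions and the fact that the monic elements of a given degree form a coset of the elements of lower degree. It therefore applies here, with $m$ in place of the degree. By Theorem \ref{T:MZV}, these formulas generate all algebraic relations. The closest earlier statement that we know is the linear independence of certain multiple Eisenstein series, viewed as functions, in \cite{CCHT26}. That work also uses expansions in Goss polynomials.
\end{remark}

We have $\zeta_A(ps)=\zeta_A(s)^p$. As for Carlitz's exponential, the logarithmic derivative of $e_A$ gives
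\begin{equation}\label{E:Bernoulli}
\frac W{e_A(W)}=1+\sum_{s\geq1,\ (q-1)\mid s}\zeta_A(s)W^s .
\end{equation}
The next theorem says that these identities account for all relations.

\begin{theorem}\label{T:zeta}
The values $\zeta_A(q^j-1)$ for $j\ge1$, together with the values $\zeta_A(s)$ for $s\geq1$ with $p\nmid s$ and $(q-1)\nmid s$, are algebraically independent over $\oE$. Every $\zeta_A(s)$ with $s\geq1$ is a polynomial in them over $\F_p$.
\end{theorem}

\begin{proof}
By \eqref{E:Bernoulli}, $\zeta_A(s)\in\F_p[\alpha_1,\alpha_2,\dots]$ when $(q-1)\mid s$, and
\[
\zeta_A(q^j-1)+\alpha_j\in\F_p[\alpha_1,\dots,\alpha_{j-1}].
\]
This gives the last assertion, and it allows us to replace $\zeta_A(q^j-1)$ by $\alpha_j$ in the first.

Let $S$ be a finite set of positive integers divisible by neither $p$ nor $q-1$, and let $q^J$ exceed all of them. Consider the point
\[
P=\bigl(\alpha_1,\dots,\alpha_J,(\zeta_A(s))_{s\in S}\bigr).
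\]
Let $I$ be its ideal over $\oE$, and let $\cV\subset\C_\infty^J\times\C_\infty^S$ be the zero set of $I$. It is irreducible, since $\oE$ is algebraically closed. We must show that $\cV$ is the whole space.

Write $(\lambda,\eta)$ for a point of this space, with $\lambda_0=1$. Let $G_s(T;\lambda)$ be the Goss polynomial formed with the $\lambda_j$ in place of the $\alpha_j$. Define
\[
\Phi_T(\lambda,\eta)=\Bigl((\lambda_j-T^{q-1}\lambda_{j-1}^q)_j,\ (\eta_s+G_s(T;\lambda))_s\Bigr).
\]
For $Q\in I$, Theorem \ref{T:Delta} gives $Q(\Phi_T(P))=\Delta(Q(P))=0$. So the coefficient of each power of $T$ in $Q\circ\Phi_T$ lies in $I$. Hence $\Phi_t(\cV)\subset\cV$ for all $t\in\C_\infty$. Since $\Phi_t$ is a triangular automorphism, $\Phi_t(\cV)=\cV$ by dimension.

Let $\tau$ be the $q$-power map, and identify $\lambda$ with $\sum\lambda_j\tau^j$ modulo $\tau^{J+1}$. Then $\Phi_t$ acts on $\lambda$ as left multiplication by $1-t^{q-1}\tau$. Every element of the skew polynomial ring $\C_\infty[\tau]$ with constant term $1$ is a product of such factors, as one sees from a complete flag in its kernel. So the fiber $\cV_\lambda$ is nonempty for every $\lambda$.

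Let $\epsilon$ generate $\F_q^\times$. The map $\Phi_t^{-1}\Phi_{\epsilon t}$ fixes $\lambda$ and translates $\eta$ by the vector $((\epsilon^s-1)G_s(t;\lambda))_s$. The translations preserving $\cV_\lambda$ form a closed subgroup of $\C_\infty^S$ which contains all these vectors. If this subgroup were proper, a nonzero additive polynomial $\sum_sf_s(\eta_s)$ would vanish on it. Then
\[
\sum_{s\in S}f_s\bigl((\epsilon^s-1)G_s(T;\lambda)\bigr)=0 .
\]
Here $\epsilon^s\ne1$, so the term of each nonzero $f_s$ has degree $sp^{e_s}$ for some $e_s\geq 0$. These degrees are distinct because $p\nmid s$, a contradiction. Hence $\cV_\lambda=\C_\infty^S$ for all $\lambda$.
\end{proof}

\begin{theorem}\label{T:LW}
Let $\xi_1,\dots,\xi_r\in\oE$ be $\F_q$-linearly independent modulo $A$. Then $e_A(\xi_1),\dots,e_A(\xi_r),\alpha_1,\alpha_2,\dots$ are algebraically independent over $\oE$.
\end{theorem}

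\begin{proof}
Let $\cV$ be the zero set of the ideal of $(\alpha_1,\dots,\alpha_J,e_A(\xi_1),\dots,e_A(\xi_r))$ over $\oE$. As in the last proof, \eqref{E:D2} and \eqref{E:D3} show that $\cV$ is mapped into itself by the action of each $1-t^{q-1}\tau$. So for every $f=1+f_1\tau+\dots+f_{J+r}\tau^{J+r}$, it contains the point
\[
\bigl(f\circ e_A \bmod\tau^{J+1},\ f(e_A(\xi_1)),\dots,f(e_A(\xi_r))\bigr).
\]
We can choose $f_1,\dots,f_J$ to give any values to the first $J$ coordinates. The $e_A(\xi_i)$ are $\F_q$-linearly independent, so the Moore determinant $\det(e_A(\xi_i)^{q^{J+j}})_{1\le i,j\le r}$ is nonzero. We can therefore choose $f_{J+1},\dots,f_{J+r}$ to give any values to the other coordinates. So $\cV$ is the whole space.
\end{proof}

\begin{example}
The quotient $\alpha_2/\alpha_1^{q+1}$ is transcendental, and it does not change when the lattice $A$ is rescaled. So there is no analogue of the Carlitz period which makes the coefficients of the exponential algebraic. Likewise, if $b\in A$ is nonconstant, then $e_A(1/b)/e_A(1/b^2)$ is transcendental. For $n=1$ such quotients lie in abelian extensions of $K$.
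\end{example}

\subsection{Logarithms of $t$-Modules}

Let $\theta\in K$ satisfy $v(\theta)<0$. We consider $t$-modules $\phi$ over $\oK$ with
\[
\phi_t=(\theta I+N)+B_1\tau+\dots+B_\ell\tau^\ell,\qquad N\text{ nilpotent}.
\]
Let $\mathcal L$ be the field generated over $\oK$ by the coordinates of all vectors $\bu$ for which $\Exp_\phi(\bu)$ is algebraic, for all such $\theta$ and $\phi$. It contains the periods of these modules, and the values at algebraic points of the product formula for $\Log_\phi$ in \cite{Gre22}.

\begin{corollary}\label{C:nolog}
We have $\mathcal L\subset\oE$. Hence $\zeta_A(\fs)$ is transcendental over $\mathcal L$ for every nonempty $\fs$.
\end{corollary}

\begin{proof}
Let $\Exp_\phi(\bu)$ be algebraic, and put $\bu'=(\theta I+N)^{-j}\bu$ with $j$ large. The point $\gamma=\Exp_\phi(\bu')$ is algebraic, since $\phi_{t^j}$ is \'etale. Since $\bu'$ is small, $\bu'=\Log_\phi(\gamma)=\sum P_i\gamma^{(i)}$, where $(i)$ denotes the $i$th Frobenius twist.

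Choose a ring $R\{\beta\}\subset\oE$, with $R\subset\tk$ finitely generated, which contains $\theta^{\pm1}$ and the entries of $\gamma$, $N$ and the $B_h$. The functional equation of $\Log_\phi$ gives
\[
(\theta-\theta^{q^i})P_i+NP_i-P_iN^{(i)}=\sum_{1\le h\le\min(i,\ell)}P_{i-h}B_h^{(i-h)}\qquad(i\geq1).
\]
The element $\theta-\theta^{q^i}=-\theta^{q^i}(1-\theta^{1-q^i})$ is a unit of $R((z))$, and the map $P\mapsto NP-PN^{(i)}$ is nilpotent. By induction all $P_i$ have entries in $R\{\beta\}$. This ring is closed, so it contains the coordinates of $\bu'$, and hence those of $\bu$. The last assertion follows from Theorem \ref{T:MZV}.
\end{proof}

\section{Values and Zeros at $p$-adic Exponents}\label{S:padic}

We begin with integer exponents, for which $q$ may still be arbitrary.

\begin{proposition}\label{P:integer}
Let $\bx\in(\oK^\times)^n$ and $s\in\Z$. Then $\zeta_A(\bx,s)\in\oK$ if $s\le0$, and $\zeta_A(\bx,s)\notin\oE$ if $s\ge1$.
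\end{proposition}

\begin{proof}
Put $Z=\zeta_A(\bx,s)$ and $\tilde x_i=x_iz_i^s$, so that $Z=\sum\tilde\bx^{-m}S_m(s)$. If $s\le0$, the sum is finite, as Kapranov observed. Indeed, a polynomial function of degree less than $(q-1)\dim V_m$ sums to zero over $V_m$.

Let $s\ge1$ and suppose that $Z\in\oE$. Let $Z_d$ be the sum of $\tilde\bx^{-m(b)}b^{-s}$ over the monic $b$ of degree at most $d$ outside $a_d+A_{<d}$. For a suitable $\beta$ and large $d$,
\[
H_d(T)=G_{s,A_{<d}}(T)+\tilde\bx^{m(a_d)}(Z_d-Z)
\]
lies in $\cO_d\{\beta\}[T]$. By \eqref{E:growth}, \eqref{E:Goss} and \eqref{E:Sbound}, we have $v(H_d(U_d))\ge w_{d+1}-O(d)$. In particular the second summand tends to $0$, so $H_d\to G_s\ne0$. This contradicts Proposition \ref{P:key}.
\end{proof}

For the rest of the section we assume that $q=p$.

\subsection{Power Sums and Zeros}

Let $y\in\Z_p\setminus\{0,-1,-2,\dots\}$. Write
\[
-y=\sum_{i\ge1}p^{e_i},\qquad e_1\le e_2\le\cdots,
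\]
with no exponent occurring more than $p-1$ times. Put
\[
\kappa_j=\sum_{i\le(p-1)j}p^{e_i},\qquad W_d(y)=\sum_{e=1}^d\kappa_{N_e}.
\]
Since $e_{i+p-1}>e_i$, we have $\kappa_j\geq p^j-1$ and $\kappa_{j+l}\ge p^{l-1}\kappa_j$. So \eqref{E:growth} gives
\begin{equation}\label{E:W}
\kappa_{N_d}/d\to\infty,\qquad \kappa_{N_{d+1}}/W_d(y)\to\infty .
\end{equation}
The following is the argument of Diaz-Vargas \cite{DV96}, applied to the valuation $\nu$.

\begin{lemma}\label{L:digits}
Let $b_1,\dots,b_{N+1}\in A$ satisfy $m(b_1)<\dots<m(b_{N+1})$. Put $a=b_{N+1}$, and let $V$ be the span of $b_1,\dots,b_N$. Then
\[
\nu\Bigl(\sum_{b\in V}\langle a+b\rangle^{-y}\Bigr)=\sum_{j=1}^N\kappa_j\bigl(m(b_{j+1})-m(b_j)\bigr).
\]
If $\deg a=d$ and $V$ is $A_{<d}$ or $V_{m(a)}$, the first coordinate of this vector is $W_d(y)$.
\end{lemma}

\begin{proof}
We have $\langle a+b\rangle=\langle a\rangle(1+b/a)$. Expand $(1+\sum c_jb_j/a)^{-y}$ and sum over $c_j\in\F_p$. By Lucas's theorem, the monomial $\prod(b_j/a)^{k_j}$ has a nonzero coefficient exactly when the $k_j$ are sums of disjoint subfamilies of $(p^{e_i})$ whose sizes are positive multiples of $p-1$. Its valuation is
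\[
\sum_j(k_1+\dots+k_j)\bigl(m(b_{j+1})-m(b_j)\bigr).
\]
We always have $k_1+\dots+k_j\ge\kappa_j$, and exactly one monomial gives equality for all $j$. This proves the formula. For the last assertion, note that $\deg b_j<e\le\deg b_{j+1}$ holds exactly for $j=N_e$.
\end{proof}

\begin{theorem}\label{T:RH}
Fix $y\in\Z_p$ and $x_2,\dots,x_n\in\oK_\infty^\times$. Apart from finitely many exceptions, the zeros of $x_1\mapsto\zeta_A(\bx,y)$ are simple, have distinct valuations, and lie in $K_\infty(x_2,\dots,x_n)$.
\end{theorem}

\begin{proof}
Write the function as $\sum c_dx_1^{-d}$, where $c_0=1$. If $y\in\{0,-1,\dots\}$, it is a polynomial and there is nothing to prove. Otherwise, extend $\nu$ to $\oK_\infty$, with values in $\mathbb Q^n$.

Let $m<m'$ in $\Gamma$ both have degree $d$, and consider the first coordinate in which they differ. By Lemma \ref{L:digits}, this coordinate of $\nu(\Sigma_{m'}(y))-\nu(\Sigma_m(y))$ is at least $\kappa_{N_d}$. By \eqref{E:growth}, the powers of $x_2,\dots,x_n$ change each coordinate by $O(d)$. So for all large $d$, the terms making up $c_d$ have distinct values of $\nu$, and $v(c_d)=W_d(y)+O(d)$.

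Thus $v(c_d)-v(c_{d-1})=\kappa_{N_d}+O(d)$. By \eqref{E:W}, this is eventually strictly increasing and tends to infinity. All but finitely many segments of the Newton polygon therefore have length one.
\end{proof}

\subsection{Non-Integer Exponents}

When $y\notin\Z$, the terms of the zeta function branch along $\fp_d$. We record the branching by a grading. The next lemma is close to the results of \cite{AMP88} on $p$-adic powers of algebraic series.

\begin{lemma}\label{L:grading}
Let $k'\subset\tk$ be finite over $k$. Let $R\subset k_\infty$ be the $k'$-algebra generated by all $\langle f\rangle^y$ with $f\in k^\times$ and $y\in\Z_p$. For large $d$, the ring $R$ has a grading by $\Z_p/\Z$ in which $k'$ has degree $0$ and $\langle f\rangle^y$ has degree $y\ord_df$.
\end{lemma}

\begin{proof}
Take $d$ so large that $\fp_d$ is unramified in $k'$ and $z_2,\dots,z_n$ are units at $\fp_d$. Then $\ord_d$ is integer valued on $k'^\times$, and $\ord_d\langle f\rangle=\ord_df$.

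Let $\mathcal G$ be the group of elements $g=c\prod\langle f_i\rangle^{y_i}$ with $c\in k'^\times$. For each $l$, choose integers $y_{i,l}\equiv y_i\pmod{p^l}$. Then
\[
g=g_lh_l^{p^l},\qquad g_l=c\prod\langle f_i\rangle^{y_{i,l}}\in k',\quad h_l\in k_\infty .
\]
If $g\in k'$, then $h_l\in k'$, because $k_\infty/k'$ is separable. Hence $\ord_d(g/c)\equiv\sum y_i\ord_df_i\pmod{p^l}$ for all $l$, so $\sum y_i\ord_df_i\in\Z$. Thus $g\mapsto\sum y_i\ord_df_i$ is a well-defined homomorphism $\mathcal G/k'^\times\to\Z_p/\Z$.

It remains to show that elements of distinct cosets of $k'^\times$ in $\mathcal G$ are linearly independent over $k'$. Let $\partial^\gamma$ be the hyperderivatives of $k_\infty$ with respect to $z_2,\dots,z_n$. They preserve $k'$, which is separable and algebraic over $\F_q(z_2,\dots,z_n)$. Each of them commutes with multiplication by $p^l$-th powers when $l$ is large. Therefore $\partial^\gamma g\in k'g$ for all $g\in\mathcal G$.

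Take a shortest linear relation and scale it to $1+g_2+\dots+g_r=0$, with the terms in distinct cosets. For $\gamma\ne0$, applying $\partial^\gamma$ gives a shorter relation, which must be trivial. So $\partial^\gamma g_2=0$ for all $\gamma\neq0$. Then $g_2\in\F_q^\times$ lies in the coset of $1$, a contradiction.
\end{proof}

\begin{theorem}\label{T:nonint}
Let $\bx_1,\dots,\bx_r\in(\oF^\times)^n$ and $y_1,\dots,y_r\in\Z_p\setminus\Z$. Suppose that $p^ey_i-p^{e'}y_j\notin\Z$ for all $i\ne j$ and all $e,e'\ge0$. Then the values $Z_i=\zeta_A(\bx_i,y_i)$ are algebraically independent over $\oF$.
\end{theorem}

\begin{proof}
Suppose not. Among the nonzero polynomials over $\oF$ which vanish at some point $(Z_1^{p^{e_1}},\dots,Z_r^{p^{e_r}})$ with $e_i\geq 0$, choose $Q$ with the least sum of partial degrees. Since $\zeta_A(\bx,y)^p=\zeta_A(\bx^p,py)$, we may assume that all $e_i=0$. We discard the variables which do not occur in $Q$. By minimality no variable occurs only through its $p$th power, so each partial derivative $Q_i$ is nonzero. By minimality again,
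\begin{equation}\label{E:partials}
Q_i(Z)\ne0\quad\text{for all }i.
\end{equation}

Choose $k'$ and a basis $\beta$ of a finite extension of $\cF$ such that $k'\{\beta\}$ is a ring containing $A$, the coefficients of $Q$, and the coordinates of the $\bx_i$ with their inverses. Let $R$ be as in Lemma \ref{L:grading}. For monic $b\in A$ we have
\[
\langle b\rangle^{-y}\in\langle\lc(b)\rangle^{-y}\bigl(1+zk'[[z]]\bigr).
\]
So $Z_i\in R\{\beta\}$. For large $d$ and $\gamma\in\Z_p/\Z$, let $\pi_\gamma$ be the projection of $R\{\beta\}$ which takes the part of degree $\gamma$ of every coefficient. It lowers $v$ by at most a constant independent of $d$.

Now write
\[
Z_i=B_i+u_i+t_i .
\]
Here $u_i$ collects the terms with $b\in a_d+A_{<d}$, the element $B_i$ collects the other terms with $\deg b\le d$, and $t_i$ collects the terms with $\deg b>d$. By Lemma \ref{L:prime}, the coefficients of $B_i$ have degree $0$ and those of $u_i$ have degree $-y_i$. By Lemma \ref{L:digits}, \eqref{E:growth} and \eqref{E:W}, for large $d$ we have
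\[
v(u_i)=W_d(y_i)+O(d),\qquad v(t_i)\ge2v(u_i).
\]
In particular $B_i\to Z_i$.

Let $w=\min_jv(u_j)$, and let $i$ be an index at which it is attained. Taylor's formula gives
\[
0=Q(Z)=Q(B)+\sum_jQ_j(B)u_j+\rho,\qquad v(\rho)\ge2w-O(1),
\]
with $\rho\in R\{\beta\}$. The classes $0,-y_1,\dots,-y_r$ in $\Z_p/\Z$ are distinct. So applying $\pi_{-y_i}$ leaves
\[
Q_i(B)u_i=-\pi_{-y_i}(\rho),\qquad\text{whence}\quad v(Q_i(B))\ge w-O(1).
\]
Some index $i$ occurs for infinitely many $d$, and $w\to\infty$. In the limit $Q_i(Z)=0$, which contradicts \eqref{E:partials}.
\end{proof}

\begin{corollary}\label{C:all}
Let $\bx\in(\oK^\times)^n$ and $y\in\Z_p$. Then $\zeta_A(\bx,y)$ is algebraic over $K$ if and only if $y\in\{0,-1,-2,\dots\}$. In particular, for every other exponent the zeta function has no algebraic zero.
\end{corollary}

\begin{proof}
Combine Proposition \ref{P:integer} with the case $r=1$ of Theorem \ref{T:nonint}.
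\end{proof}

\begin{example}
Since $K\subset k'((z))$ for some $k'$, all multiple zeta values lie in $\cF$. So Theorems \ref{T:zeta} and \ref{T:nonint} can be combined. For $A=\F_5[\theta_1,\theta_2]$ and $\mathbf 1=(1,1)$, the eight values
\begin{gather*}
\zeta_A(1),\quad\zeta_A(2),\quad\zeta_A(4),\quad\zeta_A(24),\\
\zeta_A(\mathbf 1,\tfrac12),\quad\zeta_A(\mathbf 1,\tfrac13),\quad\zeta_A(\mathbf 1,\tfrac14),\quad\zeta_A(\mathbf 1,\tfrac34)
\end{gather*}
are algebraically independent over $\oK$. For $\F_5[\theta]$, by contrast, Carlitz's formula shows that $\zeta(24)/\zeta(4)^6$ is a rational function.
\end{example}

We close with the two cases that our method leaves open.

\begin{question}
Do Theorems \ref{T:RH} and \ref{T:nonint} hold when $q\ne p$? We used $q=p$ only in Lemma \ref{L:digits}. For $\F_q[\theta]$, the substitute for that lemma is the theorem of Sheats \cite{She98}.
\end{question}

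\begin{question}
Does Theorem \ref{T:nonint} hold under the weaker assumption that $y_i/y_j\notin p^{\Z}$ for $i\ne j$? The grading of Lemma \ref{L:grading} does not separate exponents which differ by an integer.
\end{question}

\end{document}
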